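\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Per}{Per}
\allowdisplaybreaks[1]

\title[Optimal cap discrepancy and universal optimality of stripes]{On the optimal spherical cap discrepancy of curves and surfaces and the universal optimality of stripes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bilyk and Brauchart bounded the spherical cap $\mathbb L_2$-discrepancy of $s$-dimensional subsets of $\Sp^d$ from below and conjectured that their bound has the right order. We prove this for all $0<s<d$. We then find the exact asymptotic constant for curves on $\Sp^2$, for surfaces in $\Sp^3$, and for sets of half the total measure and given perimeter in $\Sp^d$, $d\le7$. For example, the least discrepancy of a curve of length $L$ on $\Sp^2$ is $(\sqrt{2\zeta(3)}+o(1))L^{-3/2}$.

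Our main theorem is a counterpart for interfaces of the universal optimality of lattices. In dimensions $d\le7$, among all periodic two-colourings of $\R^d$ with given perimeter per unit volume, equally spaced flat stripes are the unique minimizers of every non-constant completely monotone energy. In particular, the periodic ground states of the sharp-interface Ohta--Kawasaki energy at equal volume fractions are lamellar.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{spherical cap $\mathbb L_2$-discrepancy} of a Borel set $X\subset\Sp^d$, $d\ge2$, of positive and finite $s$-dimensional Hausdorff measure $\HH_s(X)$,
\begin{equation}\label{eq:def}
D_s(X):=\sqrt{\int_{-1}^1\int_{\Sp^d}\big|\mu_X(C(x,t))-\sigma_d(C(x,t))\big|^2\dd\sigma_d(x)\dd t},\qquad \mu_X:=\frac{\HH_s|_X}{\HH_s(X)},
\end{equation}
records how far $X$ is from being evenly spread. The sets $C(x,t):=\{y\in\Sp^d:x\cdot y\ge t\}$ are the caps, $\omega_d:=\HH_d(\Sp^d)$, and $\sigma_d:=\HH_d/\omega_d$. Beck \cite{Be} proved that $N$ points ($s=0$) have discrepancy at least $c_dN^{-\frac12-\frac1{2d}}$. Bilyk and Brauchart \cite{BB} extended this to $0\le s<d$. Let $a(X,s)$ be the largest number such that
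\[
\HH_s\big(\{y\in X:\|x-y\|<\eps\}\big)\ge a(X,s)\,\eps^s\qquad\text{for all }x\in X,\ 0<\eps<1.
\]
They showed that if $a(X,s)>0$ and $\HH_s(X)\ge1$, then
\begin{equation}\label{eq:BB}
D_s(X)\ge c_{d,s}\,N(X)^{-\frac{d+1}{2(d-s)}},\qquad N(X):=\frac{\HH_s(X)}{a(X,s)},
\end{equation}
and they conjectured that \eqref{eq:BB} is sharp for $0<s<d$.

Beyond the order, one wants the best constant and the shape of the best sets. For points, as explained in \cite{BB}, this leads to the universal optimality of lattices \cite{CK}, which is available in dimensions $8$ and $24$ \cite{CKMRV} and, very recently, in the plane \cite{OAI}. We show that in codimension one the role of these lattices is played by equally spaced parallel hyperplanes.

In Section~\ref{sec:stripes} we prove the main result, Theorem~\ref{thm:main}. For $d\le7$, stripes minimize all completely monotone energies simultaneously among periodic two-colourings of $\R^d$ with a given perimeter density, and nothing else does. The period lattice is arbitrary and there is no small parameter.

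In Section~\ref{sec:cor} we draw consequences for pattern formation. We identify the ground states of the Ohta--Kawasaki energy \cite{OK} at equal volume fractions, and of a large class of isotropic models in which surface tension competes with a repulsion. Stripes have long been expected to be optimal in such models. This is known in one dimension \cite{Mu,GLL}. For the Ohta--Kawasaki energy in higher dimensions, the results known to us concern the distribution of the energy \cite{ACO}, local minimality and weak coupling on a fixed torus \cite{ST,AFM}, and thin domains \cite{MS}. For rapidly decaying repulsions and surface tension close to its critical value, stripes were proved optimal in models with cubic symmetry \cite{GS,DR1} and in isotropic ones \cite{DR2}. We know of no earlier proof for isotropic models outside such perturbative regimes.

In Section~\ref{sec:order} we return to the sphere and prove the conjecture of Bilyk and Brauchart by jittered sampling. For $s=1$ the right order is also accessible through design curves of optimal length \cite{EG,Eh}; see also \cite{EGNS}.

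In Section~\ref{sec:constants} we determine optimal constants. For rectifiable curves $\Gamma\subset\Sp^2$ we obtain
\begin{equation}\label{eq:curves}
\lim_{L\to\infty}L^{3/2}\inf_{\HH_1(\Gamma)\le L}D_1(\Gamma)=\sqrt{2\zeta(3)}=1.5505\ldots.
\end{equation}
We also find the best asymptotic constant in \eqref{eq:BB} for $(d,s)=(2,1)$ and $(3,2)$, and we solve the endpoint problem $s=d\le7$, where the perimeter takes the place of $N(X)$. These results are unconditional and use no computer calculations.

We close with the sources of the method. Interpolating at the frequencies of the expected minimizer, and the use of partial products, are due to Cohn and Kumar \cite{CK}. In one dimension our auxiliary functions are relatives of the Beurling--Selberg extremal functions \cite{CLV}. That the perimeter controls the slope of the autocorrelation goes back to Matheron; see \cite{Ga}. Passing between dimensions through multiply monotone profiles is a standard device for radial positive definite functions; see \cite{Gn}. Bounding an energy by the local mass of the set is the idea behind \eqref{eq:BB}. What we add is the observation that these local bounds are exact for stripes up to the stripe width, and that this is just enough room to interpolate at all their frequencies.

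\section{Universal optimality of stripes}\label{sec:stripes}

\emph{Preliminaries:} A \emph{pattern} is a non-constant function $u:\R^d\to\{-1,1\}$ which is periodic with respect to some lattice and has bounded variation on the corresponding torus $\T$. Functions that agree almost everywhere are identified. The perimeter density and the Fourier expansion of $u$ are
\[
p(u):=\frac{|Du|(\T)}{2|\T|},\qquad u(x)=\sum_\xi\widehat u(\xi)e^{i\xi\cdot x}.
\]
\emph{Stripes of width $w$} are the patterns $\sgn\sin(\pi(x\cdot e-c)/w)$ with $\|e\|=1$ and $c\in\R$. They have $p=1/w$, and they carry the Fourier mass $8/(\pi n)^2$ at $\|\xi\|=\pi n/w$ for each odd $n\ge1$.

By Bernstein's theorem, $f$ is completely monotone on $(0,\infty)$ exactly when $f(z)=\int e^{-tz}\dd\beta(t)$ for a positive measure $\beta$ on $[0,\infty)$. We put $f(0):=f(0+)\le\infty$ and $0\cdot\infty:=0$.

For $n\ge1$ let
\[
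\Omega_n(k):=\int_{\Sp^{n-1}}\cos(ke_1)\dd\sigma_{n-1}(e),\qquad\kappa_n:=\int_{\Sp^{n-1}}|e_1|\dd\sigma_{n-1}(e).
\]
The $\Omega_n$ are normalized Bessel functions, and
\begin{equation}\label{eq:bessel}
\Omega_n'(k)=-\frac kn\,\Omega_{n+2}(k),\qquad|\Omega_n(k)|\le C(1+k)^{-\frac{n-1}2},\qquad k\ge0.
\end{equation}

\begin{thm}\label{thm:main}
Let $1\le d\le7$ and let $f$ be completely monotone. Every pattern $u$ on $\R^d$ satisfies
\begin{equation}\label{eq:main}
\sum_\xi f(\|\xi\|^2)\,|\widehat u(\xi)|^2\ \ge\ \frac8{\pi^2}\sum_{n\ge1\ \mathrm{odd}}\frac{f\big(\pi^2n^2p(u)^2\big)}{n^2}.
\end{equation}
If $f$ is not constant, equality holds if and only if $u$ consists of stripes of width $1/p(u)$.
\end{thm}

The inequality uses only one property of $u$, which we isolate for later use on the sphere. Call a probability measure $S$ on $[0,\infty)$ \emph{$d$-admissible} if $r\mapsto\int\Omega_d(kr)\dd S(k)$ is Lipschitz on $[0,\infty)$ with constant $2\kappa_d$. The radial spectrum of stripes of width one is
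\[
S_*:=\sum_{n\ge1\ \mathrm{odd}}\frac8{\pi^2n^2}\,\delta_{\pi n}.
\]

\begin{prop}\label{prop:adm}
Let $S$ be $d$-admissible, $d\le7$, and let $f$ be completely monotone. Then
\[
\int f(k^2)\dd S(k)\ge\int f(k^2)\dd S_*(k).
\]
If equality holds for a non-constant $f$, then $\int\Omega_7(k)\dd S(k)=1-2\kappa_7$.
\end{prop}

List the atoms of $S_*$ twice, $(k_1,k_2,k_3,k_4,\dots):=(\pi,\pi,3\pi,3\pi,\dots)$, and put
\[
F_n(k):=\prod_{i>n}\Big(1-\frac{k^2}{k_i^2}\Big),\quad n\ge0,\qquad\text{so that}\quad F_0(k)=\cos^2\frac k2.
\]
We need two lemmas, which are proved in Appendix~\ref{app:A}. The first is the source of the restriction $d\le7$.

\begin{lem}\label{lem:rep}
Let $n\ge1$. Then $|F_n|\le1$ on $\R$, and there is a positive measure $m_n$ on $(0,1]$ with $m_n((0,r])=O(r^2)$ such that
\begin{equation}\label{eq:rep}
1-F_n(k)=\int k^2\,\Omega_9(kr)\dd m_n(r).
\end{equation}
The measure $m_1$ gives positive mass to every open subinterval of $(0,1)$.
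\end{lem}

\begin{lem}\label{lem:rigid}
Let $u$ be a pattern with $p(u)=1$ such that
$\int_\T|u(x+e)-u(x)|\dd x=|e\cdot Du|(\T)$
for almost every unit vector $e$. Then $u$ consists of stripes of width one.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:adm}]
Let $\rho$ be the length of the projection to $\R^d$ of a uniform random point of $\Sp^6$. Then $\Omega_7(k)=\mathbb E\,\Omega_d(k\rho)$ and $\kappa_7=\kappa_d\,\mathbb E\rho$. Hence $S$ is $7$-admissible, that is,
\[
R(r):=\int\Omega_7(kr)\dd S(k)
\]
is Lipschitz with constant $2\kappa_7$. Define $R_*$ in the same way from $S_*$. Since $\int\cos(kx)\dd S_*(k)=1-2|x|$ for $|x|\le1$, we have $R_*(r)=1-2\kappa_7r$ on $[0,1]$. By \eqref{eq:bessel}, both functions are continuously differentiable for $r>0$, and we may differentiate under the integral. Therefore
\begin{equation}\label{eq:slope}
\frac r7\int k^2\,\Omega_9(kr)\dd(S_*-S)(k)=R'(r)+2\kappa_7\ge0,\qquad0<r\le1.
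\end{equation}

For $n\ge0$ and $t\ge0$ let
\[
g_n(t):=\int F_n(k)\,e^{-tk^2}\dd(S-S_*)(k).
\]
The function $F_0$ is non-negative and vanishes on the support of $S_*$, so $g_0(t)\ge0$ for all $t$. For $n\ge1$, the growth bound on $m_n$ shows that $\int k^2(1+kr)^{-4}\dd m_n(r)$ is bounded in $k$. Thus Fubini's theorem applies to \eqref{eq:rep}, and since $S$ and $S_*$ have the same mass, \eqref{eq:slope} gives
\begin{equation}\label{eq:gn0}
g_n(0)=\int(1-F_n)\dd(S_*-S)=\int\frac7r\big(R'(r)+2\kappa_7\big)\dd m_n(r)\ge0,\qquad n\ge1.
\end{equation}

These two kinds of positivity can be combined. From $k_n^2F_{n-1}=(k_n^2-k^2)F_n$ we get
\[
F_n(k)e^{-tk^2}=e^{-tk_n^2}F_n(k)+\int_0^tk_n^2e^{-vk_n^2}\,F_{n-1}(k)e^{-(t-v)k^2}\dd v,
\]
and hence
\begin{equation}\label{eq:rec}
g_n(t)=e^{-tk_n^2}g_n(0)+\int_0^tk_n^2e^{-vk_n^2}\,g_{n-1}(t-v)\dd v.
\end{equation}
By induction, $g_n(t)\ge0$ for all $n$ and $t$. As $n\to\infty$ the functions $F_n$ tend to $1$ pointwise and boundedly, so
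\[
g(t):=\int e^{-tk^2}\dd(S-S_*)(k)=\lim_{n\to\infty}g_n(t)\ge0.
\]
Integration against $\beta$ proves the inequality.

The integral $\int f(k^2)\dd S_*$ is finite. So if equality holds and $f$ is not constant, then $g(t)=0$ for some $t>0$. Put $t_n:=\frac t2n^{-3/2}$, so that $\sum_{n\ge2}t_n<t$. By \eqref{eq:rec} we have $g_1\ge e^{-\pi^2t}g_1(0)$ on $[0,t]$, and a bound $g_{n-1}\ge c\ge0$ on $[a,t]$ implies $g_n\ge c\,(1-e^{-t_nk_n^2})$ on $[a+t_n,t]$. Consequently
\[
0=g(t)\ge e^{-\pi^2t}g_1(0)\prod_{n\ge2}\big(1-e^{-t_nk_n^2}\big).
\]
The product is positive because $k_n\ge\pi(n-1)$. Thus $g_1(0)=0$. By \eqref{eq:gn0} and the last part of Lemma~\ref{lem:rep}, $R'=-2\kappa_7$ on $(0,1)$, and so $R(1)=1-2\kappa_7$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Adding variables on which $u$ does not depend and rescaling, we may assume $d=7$ and $p(u)=1$. Let $S:=\sum_\xi|\widehat u(\xi)|^2\delta_{\|\xi\|}$, a probability measure, and let
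\[
U(y):=\frac1{|\T|}\int_\T u(x)u(x+y)\dd x=\sum_\xi|\widehat u(\xi)|^2\cos(\xi\cdot y).
\]
The mean of $U$ over the sphere of radius $r$ is $R(r)$. For a unit vector $e$,
\begin{equation}\label{eq:lip}
|U(re)-U(r'e)|\le\frac1{|\T|}\int_\T|u(x+re)-u(x+r'e)|\dd x\le|r-r'|\,\frac{|e\cdot Du|(\T)}{|\T|}.
\end{equation}
The mean of the last fraction over $e$ is $\kappa_7|Du|(\T)/|\T|=2\kappa_7$. So $S$ is $7$-admissible and \eqref{eq:main} follows. If equality holds for a non-constant $f$, then $R(0)-R(1)=2\kappa_7$. Hence \eqref{eq:lip} with $r=1$, $r'=0$ is an equality for almost every $e$, and Lemma~\ref{lem:rigid} applies. Conversely, stripes give equality by the description of their spectrum.
\end{proof}

\section{Corollaries on pattern formation}\label{sec:cor}

The sharp-interface Ohta--Kawasaki energy per unit volume of a pattern with equal volume fractions, that is, with $\widehat u(0)=0$, is
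\[
\mathcal E_\gamma(u):=p(u)+\frac\gamma{|\T|}\int_\T\|\nabla\phi\|^2\dd x,\qquad-\Delta\phi=u,\quad\gamma>0.
\]

\begin{cor}\label{cor:OK}
Let $d\le7$. On every flat torus, every pattern with mean zero satisfies
\[
\frac1{|\T|}\int_\T\|\nabla\phi\|^2\dd x\ge\frac1{12\,p(u)^2}\qquad\text{and}\qquad\mathcal E_\gamma(u)\ge\frac32\Big(\frac\gamma6\Big)^{1/3}.
\]
The second bound is attained exactly by the stripes of width $w_\gamma:=(6/\gamma)^{1/3}$.
\end{cor}

\begin{proof}
Take $f(z)=1/z$ in Theorem~\ref{thm:main} and use $\sum_{n\ \mathrm{odd}}n^{-4}=\pi^4/96$. The function $p+\gamma/(12p^2)$ has its only minimum at $p=1/w_\gamma$.
\end{proof}

Thus on a cubic torus whose side is a multiple of $2w_\gamma$, however large, every global minimizer is lamellar. On arbitrary cubic tori the minimum tends to $\frac32(\gamma/6)^{1/3}$ as the side tends to infinity, since stripes of nearly optimal width then fit.

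\begin{rmk}
For $d=3$ the first inequality has a short direct proof which shows the mechanism. Let $p(u)=1$. We have $k^{-2}\ge(1-\cos k)/(2k^2)$, with equality on the support of $S_*$. The right-hand side is the Fourier transform of $\mathbf 1_{\{\|y\|<1\}}/(8\pi\|y\|)$. By \eqref{eq:lip} the spherical means of $U$ are at least $1-r$. The energy is therefore at least $\int_0^1\frac r2(1-r)\dd r=\frac1{12}$.
\end{rmk}

Next let $V(y)=f(\|y\|^2)$, where $f\not\equiv0$ is completely monotone and $\int_{\R^d}\min(1,\|y\|)V(y)\dd y<\infty$. Examples are $(1+\|y\|)^{-q}$ with $q>d$, the Riesz kernels $\|y\|^{-q}$ with $d<q<d+1$, and $e^{-\|y\|}/\|y\|$. For $J>0$ consider
\[
\mathcal F_J(u):=J\,p(u)-\frac1{|\T|}\int_\T\int_{\R^d}|u(x+y)-u(x)|\,V(y)\dd y\dd x.
\]
Functionals of this type are studied in \cite{DR2}.

\begin{cor}
Let $d\le7$ and $J>0$. If a pattern $u$ does not consist of stripes, then the stripes of width $1/p(u)$ have strictly smaller energy $\mathcal F_J$. In particular, a minimizer of $\mathcal F_J$ among all periodic functions with values $\pm1$ is constant or consists of stripes.
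\end{cor}

\begin{proof}
The kernel $V$ is a positive mixture of Gaussians $e^{-t\|y\|^2}$, $t>0$, and $|u(x+y)-u(x)|=1-u(x)u(x+y)$. For one Gaussian the normalized double integral equals
\[
\Big(\frac\pi t\Big)^{d/2}\Big(1-\sum_\xi e^{-\|\xi\|^2/(4t)}|\widehat u(\xi)|^2\Big).
\]
Apply Theorem~\ref{thm:main} and integrate in $t$. All energies are finite by \eqref{eq:lip}.
\end{proof}

The function $F_1$ alone gives a sharp inequality of Sturm--Hurwitz type.

\begin{cor}
Let $d\le7$ and $k_0>0$. If $u$ is a pattern with $\widehat u(\xi)=0$ for $\|\xi\|<k_0$, then $p(u)\ge k_0/\pi$, with equality only for stripes.
\end{cor}

\begin{proof}
Normalize $p(u)=1$ and suppose $k_0\ge\pi$. The function $F_1(k)=\cos^2(k/2)/(1-k^2/\pi^2)$ is non-positive for $k\ge\pi$ and vanishes on the support of $S_*$. With \eqref{eq:gn0} this gives $g_1(0)=0$. As shown in Section~\ref{sec:stripes}, $u$ then consists of stripes of width one, and so $k_0=\pi$.
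\end{proof}

\section{Discrepancy of sets of arbitrary dimension: the sharp order}\label{sec:order}

We now prove the conjecture of Bilyk and Brauchart. Constants in this section depend only on $d$ and $s$.

\begin{thm}\label{thm:order}
Let $d\ge2$ and $0<s<d$. There are compact sets $X_n\subset\Sp^d$, $n\ge1$, with $\HH_s(X_n)\asymp n^{1-s/d}$ and $a(X_n,s)\ge c>0$ such that
\[
D_s(X_n)\le C\,n^{-\frac{d+1}{2d}}\le C'\,N(X_n)^{-\frac{d+1}{2(d-s)}}.
\]
\end{thm}

\begin{proof}
Put $\delta:=n^{-1/d}$. Partition $\Sp^d$ into $n$ cells of equal measure and diameter $O(\delta)$; see \cite{Le}. The product of $d$ copies of the two-piece self-similar Cantor set with ratio $2^{-d/s}$ is Ahlfors regular of dimension $s$. Scale it to diameter $\delta$ and map it to the sphere by the exponential map at a fixed point $o$. Call the image $Z$; then $\HH_s(Z)\asymp\delta^s$.

Choose independent rotations $O_1,\dots,O_n$, where $O_i$ has the Haar distribution conditioned on $O_io$ lying in the $i$-th cell, and put $X:=\bigcup_iO_iZ$. The law of $O_j$ is absolutely continuous and $\sigma_d(Z)=0$. By Fubini's theorem, almost surely $\HH_s(O_iZ\cap O_jZ)=0$ for $i\ne j$. Hence $\HH_s(X)\asymp n\delta^s$ and $\mu_X=\frac1n\sum_i\mu_{O_iZ}$.

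The average of the laws of the $O_i$ is Haar measure, so $\mathbb E\mu_X=\sigma_d$. Each $O_iZ$ stays in a fixed ball of radius $O(\delta)$. For fixed $x$, the number $\mu_{O_iZ}(C(x,t))\in[0,1]$ is therefore deterministic unless $t$ lies in an interval of length $O(\delta)$. By independence, $\mathbb E\,D_s(X)^2\le C\delta/n$. Let $X_n$ be a realization satisfying this bound.

Finally, take a ball of radius $\eps<1$ centred on $X_n$, and let $C_0$ be a large constant. If $\eps\le C_0\delta$, the piece containing the centre contributes at least $c\eps^s$. Otherwise the ball contains at least $c(\eps/\delta)^d$ whole pieces, of total measure at least $c'\eps^s$.
\end{proof}

\section{Refinements: the optimal constants}\label{sec:constants}

Let $G_\ell$ be the Gegenbauer polynomial of degree $\ell$ for $\Sp^d$, with $G_\ell(1)=1$. The Mehler--Heine formula and the decay of Jacobi polynomials \cite[Theorems 8.1.1 and 7.32.2]{Sz} give
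\begin{equation}\label{eq:MH}
\sup_{\ell\ge0}|G_\ell(\cos\theta)-\Omega_d(\ell\theta)|\to0\qquad\text{as }\theta\to0.
\end{equation}
For a signed measure $\nu$ on $\Sp^d$, let $\nu_\ell$ be its component in the spherical harmonics of degree $\ell$. Norms are taken in $L^2(\sigma_d)$, and a function $u$ is identified with $u\sigma_d$. Stolarsky's principle for measures \cite{St,BDM} and the Gegenbauer expansion of the distance (see, e.g., \cite{BSSW}) state that $D_s(X)=\DD(\mu_X)$, where
\[
\DD(\nu)^2:=\sum_{\ell\ge1}\lambda_\ell\|\nu_\ell\|^2,\qquad\lambda_\ell:=A_d\,\frac{\Gamma(\ell-\frac12)}{\Gamma(\ell+d+\frac12)}\sim A_d\,\ell^{-d-1},
\]
and
\[
A_d:=\frac{2^{d-1}\Gamma(\frac{d+1}2)^2}{\pi}\cdot\frac{\omega_{d-1}}{d\,\omega_d},\qquad A_2=\frac18,\quad A_3=\frac8{3\pi^2}.
\]
The seminorm $\DD$ is bounded by a constant times the total variation. For $\nu$ of total mass zero, $\DD(\nu)^2$ is a constant multiple of $-\iint\|x-y\|\dd\nu(x)\dd\nu(y)$.

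All our constructions are built from parallels, as are the point sets of \cite{BMO}. The next lemma, proved in Appendix~\ref{app:B}, gives their discrepancy. Here $\theta$ is the colatitude.

\begin{lem}\label{lem:zonal}
Let $(\beta_n)$ be a bounded real sequence. Suppose that $\nu^K=\sum_{n\ge0}\beta_n\cos(nK\theta)\,\sigma_d$ when tested against polynomials. Then, as the integer $K$ tends to infinity,
\[
K^{d+1}\DD(\nu^K)^2\to\frac{A_d}2\sum_{n\ge1}\frac{\beta_n^2}{n^{d+1}}.
\]
\end{lem}

\subsection{Sets of half the total measure}
For $s=d$ no lower bound in terms of the measure alone is possible, and the natural budget is the perimeter $\Per(X)$.

\begin{thm}\label{thm:half}
Let $2\le d\le7$. Then
\[
\lim_{P\to\infty}\Big(\frac P{\omega_d}\Big)^{d+1}\inf_{\substack{\sigma_d(X)=1/2\\ \Per(X)\le P}}D_d(X)^2=\frac{8A_d}{\pi^{d+3}}\big(1-2^{-d-3}\big)\,\zeta(d+3).
\]
\end{thm}

\begin{proof}
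Put $w:=\omega_d/P$ and $u:=2\cdot\mathbf 1_X-1$, so that $D_d(X)=\DD(u)$ and $u_0=0$. Let $\gamma$ be a uniformly random geodesic of unit speed. Then
\[
U(\theta):=\mathbb E\big[u(\gamma(0))u(\gamma(\theta))\big]=\sum_\ell\|u_\ell\|^2G_\ell(\cos\theta).
\]
For smooth $v$, invariance under the geodesic flow gives
\[
\mathbb E|v(\gamma(\theta))-v(\gamma(\theta'))|\le\kappa_d|\theta-\theta'|\int\|\nabla v\|\dd\sigma_d.
\]
By smooth approximation of $u$, the function $r\mapsto U(wr)$ is Lipschitz with constant $2\kappa_d$.

Consider any sequence of competitors with $w\to0$. Along a subsequence, the probability measures $\sum_\ell\|u_\ell\|^2\delta_{\ell w}$ converge vaguely to a measure $S$ on $[0,\infty)$. By \eqref{eq:MH} and \eqref{eq:bessel}, $U(wr)\to\int\Omega_d(kr)\dd S(k)$ for every $r>0$. The limit has the same Lipschitz constant and tends to $1$ as $r\to0$. So $S$ has mass one and is $d$-admissible.

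For fixed $M$ we have $\lambda_\ell\ge(1-o(1))A_dw^{d+1}\min\big(M,(\ell w)^{-d-1}\big)$ uniformly in $\ell\ge1$. Let $w\to0$ and then $M\to\infty$. Proposition~\ref{prop:adm} with $f(z)=z^{-(d+1)/2}$ yields
\[
\liminf\frac{\DD(u)^2}{A_dw^{d+1}}\ge\int k^{-d-1}\dd S\ge\int k^{-d-1}\dd S_*=\frac8{\pi^{d+3}}\sum_{n\ge1\ \mathrm{odd}}n^{-d-3}.
\]
This is the lower bound.

For the upper bound take $u=\sgn\cos K\theta$ with $K$ odd. Reflection in the equator shows that $\sigma_d(X)=\frac12$, and a Riemann sum gives $\Per(X)\sim\omega_dK/\pi$. Apply Lemma~\ref{lem:zonal} with $|\beta_n|=4/(\pi n)$ for odd $n$ and $\beta_n=0$ for even $n$.
\end{proof}

\subsection{Curves and surfaces}

\begin{thm}\label{thm:codim}
For $d=2$ and $d=3$,
\begin{equation}\label{eq:codim}
\lim_{N\to\infty}N^{d+1}\inf_{N(X)\le N}D_{d-1}(X)^2=2A_d\,\zeta(d+1)=\begin{cases}\zeta(3)/4,&d=2,\\ 8\pi^2/135,&d=3.\end{cases}
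\end{equation}
Moreover, \eqref{eq:curves} holds, whether the infimum is taken over all rectifiable curves or only over simple closed ones.
\end{thm}

Here the local information is a lower bound on the mass of balls, so the auxiliary function has to be decreasing. It is constructed in Appendix~\ref{app:B}. We write radial functions and their Fourier transforms $\widehat h(\xi)=\int h(x)e^{-i\xi\cdot x}\dd x$ as functions of the radius.

\begin{lem}\label{lem:h}
Let $d\in\{2,3\}$. There is an integrable, radial, non-increasing function $h\ge0$ on $\R^d$, supported in the unit ball, with $\widehat h(k)\le k^{-d-1}$ for all $k>0$. Its marginal $h_1(t):=\int_{\R^{d-1}}h(t,z)\dd z$ is continuous, and
\[
h_1(0)-\widehat h(0)=2\zeta(d+1)(2\pi)^{-d-1}.
\]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:codim}]
Let $v_{d-1}$ be the volume of the unit ball of $\R^{d-1}$, and note that $\omega_d=2\pi v_{d-1}$.

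\emph{Lower bound.} Put $w:=2\pi/N$. For large $N$, every competitor $\mu=\mu_X$ in \eqref{eq:codim} satisfies
\begin{equation}\label{eq:pairs}
(\mu\times\mu)\{\|x-y\|<\eps\}\ge\frac{\eps^{d-1}}N,\qquad0<\eps\le2w,
\end{equation}
and we use nothing else.

Fix a smooth, radial, non-increasing probability density $\varphi$ on $\R^d$ with support in a small ball and $\widehat\varphi\ge0$. Then $H:=h*\varphi$ is smooth, radial, non-increasing and supported in the ball of radius $2$. It satisfies $\widehat H(k)\le k^{-d-1}$ and $\widehat H(0)=\widehat h(0)$. Let $\eta_\ell$ be the Funk--Hecke eigenvalues, with respect to $\sigma_d$, of the kernel
\[
H^w(x,y):=\omega_dw^{-d}H(\|x-y\|/w).
\]
By \eqref{eq:MH}, $\eta_\ell=\widehat H(\ell w)+o(1)$ uniformly in $\ell$. Applying the Laplacian three times gives $|\eta_\ell|\le C(\ell w)^{-6}$. Use the first estimate when $\ell w$ is at most a large constant and the second otherwise. This gives $\eta_\ell\le(1+o(1))(\ell w)^{-d-1}$ uniformly in $\ell\ge1$. Since $\lambda_\ell\sim A_d\ell^{-d-1}$ and the $\eta_\ell$ are bounded, it follows that
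\[
\eta_\ell\le(1+o(1))\frac{\lambda_\ell}{A_dw^{d+1}}\qquad\text{uniformly in }\ell\ge1.
\]
Summing against $\|\mu_\ell\|^2$, we obtain
\[
(1+o(1))\frac{\DD(\mu)^2}{A_dw^{d+1}}\ge\iint H^w\dd\mu\dd\mu-\eta_0.
\]
Because $H$ is non-increasing, \eqref{eq:pairs} implies
\[
\iint H^w\dd\mu\dd\mu\ge\frac{\omega_d}{wN}\int_0^2(-H'(r))\,r^{d-1}\dd r=\int_{\R^{d-1}}H(0,z)\dd z.
\]
Now $\eta_0\to\widehat h(0)$ as $N\to\infty$, and the last integral tends to $h_1(0)$ as the support of $\varphi$ shrinks. Lemma~\ref{lem:h} gives $\liminf N^{d+1}\DD(\mu)^2\ge2A_d\zeta(d+1)$.

\emph{Lower bound for curves.} Let $\Gamma=\gamma([0,1])$ with $\gamma$ Lipschitz and $0<L_0:=\HH_1(\Gamma)\le L$. Put $m(t):=\HH_1(\gamma([0,t]))$, and let $\tau(x)$ be the time at which $x\in\Gamma$ is first visited. As $m$ is continuous, $m\circ\tau$ maps $\HH_1|_\Gamma$ to Lebesgue measure on $[0,L_0]$. The connected set $\gamma([0,\tau(x)])$ either lies in the ball of radius $\eps$ about $x$ or meets it in length at least $\eps$. Ordering pairs by $\tau$, we find
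\[
(\mu_\Gamma\times\mu_\Gamma)\{\|x-y\|<\eps\}\ge\frac2{L_0^2}\int_0^{L_0}\min(\eps,m)\dd m=1-\Big(1-\frac\eps{L_0}\Big)_+^2\ge\frac{2\eps}L-\frac{\eps^2}{L^2}.
\]
So \eqref{eq:pairs} holds with $N=\frac L2+1$ for large $L$. This gives the lower bound in \eqref{eq:curves}.

\emph{Upper bound.} Now let $w:=\pi/K$ with $K$ a large integer, and let $Y_j$ be the parallel $\{\theta=jw\}$. By Poisson summation,
\[
\frac w{\omega_d}\sum_{j=1}^{K-1}\HH_{d-1}|_{Y_j}=\Big(1+2\sum_{n\ge1}\cos(2nK\theta)\Big)\sigma_d
\]
when tested against polynomials. Let $X:=\bigcup_{200\le j\le K-200}Y_j$. Omitting the other parallels changes this measure by $O(w^d)=o(w^{(d+1)/2})$ in total variation. Lemma~\ref{lem:zonal} therefore gives
\begin{equation}\label{eq:parallels}
\HH_{d-1}(X)\sim2Kv_{d-1},\qquad D_{d-1}(X)^2\sim2A_d\,\zeta(d+1)\,(2K)^{-d-1}.
\end{equation}

To finish the proof of \eqref{eq:codim} we check that $a(X,d-1)\ge v_{d-1}$. Consider a circle or a two-dimensional sphere of radius $\rho$. A ball of radius $\eps\le2\rho$ centred on it cuts out measure at least $v_{d-1}\eps^{d-1}$; for the sphere this is Archimedes' formula. This settles the case $x\in Y_j$, $\eps\le2\sin jw$.

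Otherwise assume by symmetry that $j\le K/2$, so that $jw<\pi/6$ and $\eps\ge300w$. At least $25$ indices $i$ satisfy $\eps/8\le(i-j)w\le\eps/4$. Each such $Y_i$ has radius at least $\eps/10$ and passes within $\eps/4$ of $x$. It contributes at least $v_{d-1}(\eps/5)^{d-1}$, which suffices.

\emph{Upper bound for curves.} Let $d=2$. For each pair of consecutive circles $Y_j,Y_{j+1}\subset X$, choose an interval $I_j$ of longitudes, centred at $0$ or $\pi$ according to the parity of $j$, with
\[
|I_j|\,\big(\sin jw+\sin(j+1)w\big)=2w.
\]
Replace the two arcs of $Y_j$ and $Y_{j+1}$ over $I_j$ by the two meridian segments joining their ends. The result is a simple closed curve $\Gamma$ of the same length as $X$.

We have $\mu_\Gamma-\mu_X=\sum_j\nu^{(j)}$, where $\nu^{(j)}$ has mass zero and total variation $O(w^2)$, and is supported in a set of diameter $O(w)$ in the band $jw\le\theta\le(j+1)w$. Use the Lipschitz property of the distance when $|i-j|$ is bounded, and its mixed second derivatives otherwise. This gives
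\[
\Big|\iint\|x-y\|\dd\nu^{(i)}(x)\dd\nu^{(j)}(y)\Big|\le\frac{Cw^5}{1+|i-j|}.
\]
Hence $\DD(\mu_\Gamma-\mu_X)^2=O(w^4\log K)=o(w^3)$. By \eqref{eq:parallels}, $\HH_1(\Gamma)\sim4K$ and $D_1(\Gamma)^2\sim2\zeta(3)(4K)^{-3}$.
\end{proof}

\subsection{Further remarks}
Several questions remain open. The proof of Lemma~\ref{lem:rep} uses up the double zero of the profile of $F_1$, and we do not know whether Theorem~\ref{thm:main} holds for $d\ge8$. Inequality \eqref{eq:main} is valid for all volume fractions, but it does not identify the minimizers when a fraction other than $\frac12$ is prescribed. Finally, for $s>0$ we have not determined the best constant in \eqref{eq:BB} outside the two cases of Theorem~\ref{thm:codim}. Curves in $\Sp^3$ are the natural next case.

\appendix

\section{Proofs of Lemmas \ref{lem:rep} and \ref{lem:rigid}}\label{app:A}

\begin{proof}[Proof of Lemma~\ref{lem:rep}]
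Let $\CC_R$ be the cone of functions $\int\Omega_9(kr)\dd m(r)$, where $m$ is a finite positive measure on $[0,R]$. These are the Fourier transforms of the rotation invariant finite positive measures on the closed ball of radius $R$ in $\R^9$. We use three facts.

(a) By convolution, the product of two functions in $\CC_{1/2}$ lies in $\CC_1$.

(b) If $F\in\CC_R$ and $F(0)=1$, then $(1-F)/k^2\in\CC_R$. Indeed, by \eqref{eq:bessel},
\[
\frac{1-\Omega_9(kr)}{k^2}=\frac19\int_0^r\rho\,\Omega_{11}(k\rho)\dd\rho,
\]
and $\Omega_{11}(k\rho)\in\CC_\rho$ by projection from $\R^{11}$ to $\R^9$.

(c) Let $\psi\ge0$ be smooth on $[0,R]$ with $\psi(R)=\psi'(R)=0$, and put $\Phi(z):=\psi(\sqrt z)/\sqrt z$. If $\Phi'''\le0$ on $(0,R^2]$, then
\[
T_R[\psi](k):=\int_0^R\psi(r)\,\frac{\sin kr}k\dd r\quad\text{belongs to }\CC_R.
\]
To see this, note that $\Phi''(R^2)\ge0$, because $\Phi\ge0$ has a double zero at $R^2$. Taylor's formula
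\[
\Phi(r^2)=\frac{\Phi''(R^2)}2(R^2-r^2)^2+\frac12\int_0^{R^2}\big(-\Phi'''(z)\big)(z-r^2)_+^2\dd z
\]
writes $\psi(r)/r$ as a positive mixture of the functions $(\rho^2-r^2)_+^2$, $\rho\le R$. The projection of $\sigma_8$ to $\R^3$ has density proportional to $(1-r^2)_+^2$, so
\[
\int_0^\rho r(\rho^2-r^2)^2\,\frac{\sin kr}k\dd r=\frac8{105}\,\rho^7\,\Omega_9(k\rho).
\]
This proves (c). The resulting measure is finite, as one sees by setting $k=0$.

The condition $\Phi'''\le0$ holds whenever $\Phi$ is a product of functions that are completely monotone on $(0,R^2]$, meaning that their derivatives of orders $0,1,2,\dots$ alternate in sign there. The functions $z^{-1/2}$ and $1-\sqrt z$ have this property on $(0,1]$. By their product expansions, so do $\cos(\pi\sqrt z/2)$ and $\sin(\pi\sqrt z)/\sqrt z$, and so does $\cos(\pi\sqrt z)$ on $(0,\frac14]$.

Now put
\[
Q_j(k):=\prod_{i>j}\Big(1-\frac{k^2}{\pi^2(2i-1)^2}\Big),\qquad\text{so that}\quad F_{2j}=Q_j^2,\quad F_{2j+1}=Q_jQ_{j+1}.
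\]
We have $Q_0(k)=\cos(k/2)$ and, with constants $c_j>0$,
\begin{equation}\label{eq:Qj}
Q_j(k)=c_j\int_0^{1/2}\cos^{2j-1}(\pi r)\cos kr\dd r,\qquad j\ge1.
\end{equation}
For $j=1$ this is a direct integration, with $c_1=\pi$. The general case follows by induction from $(\partial_r^2+\pi^2n^2)\cos^n\pi r=\pi^2n(n-1)\cos^{n-2}\pi r$. In particular $|Q_j|\le Q_j(0)=1$, and so $|F_n|\le1$. We show that $(1-F_n)/k^2\in\CC_1$ in four cases.

\emph{The case $n=1$.} Direct integration gives $(1-F_1)/k^2=T_1[\cos^2(\pi r/2)]$, and (c) applies. By Leibniz' rule $-\Phi'''(z)\ge\frac{15}8z^{-7/2}\cos^2(\pi\sqrt z/2)>0$ on $(0,1)$. This proves the assertion about $m_1$.

\emph{The case $n=2$.} We have
\[
T_1[(1-r)\sin\pi r](k)=\frac{4\pi\cos^2(k/2)}{(k^2-\pi^2)^2}=\frac4{\pi^3}F_2(k).
\]
Apply (c) and then (b).

\emph{The case $n\ge4$.} Integration by parts in \eqref{eq:Qj} shows that $Q_j$ is a positive multiple of $T_{1/2}[\cos^{2j-2}(\pi r)\sin\pi r]$. By (c), $Q_j\in\CC_{1/2}$ for $j\ge2$. Apply (a) and (b).

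\emph{The case $n=3$.} Write $1-F_3=(1-Q_2)+Q_2(1-Q_1)$. By (a) and (b) it suffices to show that $(1-Q_1)/k^2\in\CC_{1/2}$. Integration by parts gives $(1-Q_1)/k^2=T_{1/2}[1-\sin\pi r]$. Here $\Phi(z)=z^{-1/2}-\sin(\pi\sqrt z)/\sqrt z$. The subtracted function is completely monotone, so its third derivative is largest in modulus at $0$, where the modulus is $\pi^7/840<4$. On $(0,\frac14]$ the third derivative of $z^{-1/2}$ is at most $-240$. Thus (c) applies.

It remains to bound $m_n$ near $0$. Since $|1-F_n|\le2$, Parseval's formula in $\R^9$ gives
\[
m_n([0,r])\le e\int e^{-\rho^2/r^2}\dd m_n(\rho)\le Cr^9\int_0^\infty k^{-2}e^{-r^2k^2/4}k^8\dd k=C'r^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
By the slicing theory of functions of bounded variation \cite[Section 3.11]{AFP}, $u$ is a step function on almost every line parallel to $e$, and $|e\cdot Du|(\T)=2\int_\T J_e(x)\dd x$, where $J_e(x)$ counts the jumps on the segment $[x,x+e]$. Since $|u(x+e)-u(x)|\le2\min(1,J_e(x))$, the hypothesis gives $J_e\le1$ almost everywhere. So on almost every line the jumps are at least one unit apart.

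Let $B$ be an open ball of diameter one on which $u$ is not constant. For almost all $(x,y,t)\in B\times B\times(0,1)$,
\[
u(x)=u(y)\quad\Longrightarrow\quad u((1-t)x+ty)=u(x).
\]
Let $E_\pm:=B\cap\{u=\pm1\}$, and let $Z_\pm$ be the support of Lebesgue measure restricted to $E_\pm$. If $x,y$ are independent and uniform on $E_+$, then $(1-t)x+ty$ has a continuous density whose support is $(1-t)Z_++tZ_+\supset Z_+$. For almost every $t$ this density vanishes almost everywhere outside $E_+$. It follows that $Z_+$ is convex, and that $u=1$ almost everywhere on an open set which is dense in $Z_+$. The same holds for $Z_-$ with the opposite sign. These two convex sets thus have disjoint interiors and cover $B$. Hence $E_+$ and $E_-$ are the two parts into which a hyperplane cuts $B$.

Let $\Sigma$ be the closed set of points near which $u$ is not constant. In every ball of diameter one, $\Sigma$ is empty or is a single hyperplane section. By continuation along these sections, $\Sigma$ is a union of complete hyperplanes at mutual distances at least one. They are parallel, and $u$ changes sign across each of them. The sequence of gaps is periodic with mean $1/p(u)=1$. So every gap equals one.
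\end{proof}

\section{Proofs of Lemmas \ref{lem:zonal} and \ref{lem:h}}\label{app:B}

\begin{proof}[Proof of Lemma~\ref{lem:zonal}]
Let $c^M:=\cos M\theta$ with $M$ a large integer. Then $\|c^M\|^2\to\frac12$, and
\[
(\Delta+M^2)c^M=-(d-1)M\cot\theta\,\sin M\theta
\]
has norm $O(M\sqrt{\log M})$. Hence the components of $c^M$ with $|\ell-M|>\sqrt M$ have total norm $o(1)$.

The low degrees need a stronger estimate. The function $G_\ell(\cos\theta)$ is a cosine polynomial of degree $\ell$ with non-negative coefficients of sum one \cite[(4.9.19)]{Sz}. The $m$-th Fourier coefficient of $|\sin\theta|^{d-1}$ is $O(|m|^{-d})$. For $\ell\le M/2$ we therefore have $\int c^MG_\ell(\cos\theta)\dd\sigma_d=O(M^{-d})$. The harmonics of degree $\ell$ have dimension $O(\ell^{d-1})$, so
\[
\sum_{1\le\ell\le M/2}\lambda_\ell\|(c^M)_\ell\|^2\le CM^{-2d}\sum_{\ell\ge1}\ell^{-2}=o(M^{-d-1}).
\]
Thus, up to an error with $\DD$-seminorm $o(M^{-(d+1)/2})$, we may replace $c^M$ by its part with $|\ell-M|\le\sqrt M$. Consequently $\DD(c^M)^2\sim\frac12A_dM^{-d-1}$, and for fixed $n\ne n'$ the functions $c^{nK}$ and $c^{n'K}$ are asymptotically orthogonal with respect to $\DD$.

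This proves the lemma for finite sums. The tail $n>n_0$ has seminorm at most $CK^{-(d+1)/2}\sum_{n>n_0}n^{-(d+1)/2}$, and the series converges because $d\ge2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:h}]
For $0\le r\le1$ and $b>0$ put
\[
\psi_b(r):=\frac{\sinh^2(b(1-r)/2)}{\sinh^2(b/2)},\qquad q_b:=\frac{(b/2)^2}{\sinh^2(b/2)}\le1,\qquad W(k):=\frac{\sin^2(k/2)}{(k/2)^2},
\]
with the limiting values $\psi_0(r)=(1-r)^2$ and $q_0=1$. Then $\psi_b''=b^2\psi_b+2q_b$, $\psi_b(0)=1$ and $\psi_b(1)=\psi_b'(1)=0$. Two integrations by parts give
\[
T_1[\psi_b](k)=\frac{1-q_bW(k)}{k^2+b^2}.
\]
For $\chi_b:=(\psi_0-\psi_b)/b^2$ it follows that
\begin{equation}\label{eq:chi}
T_1[\chi_b](k)=\frac1{k^2(k^2+b^2)}-\frac{W(k)}{b^2}\Big(\frac1{k^2}-\frac{q_b}{k^2+b^2}\Big)\le\frac1{k^2(k^2+b^2)},
\end{equation}
with equality at $k=2\pi,4\pi,\dots$.

We claim that $\chi_b(r)/r$ is non-increasing, and hence non-negative since it vanishes at $1$. The function $r\chi_b'-\chi_b$ vanishes at $0$ and at $1$, and its derivative is $r\chi_b''$. Since $\chi_b'''=-\psi_b'\ge0$, this derivative can change sign only from negative to positive. Thus $r\chi_b'-\chi_b\le0$, as claimed.

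We have $\chi_b\le b^{-2}$, and $\chi_b$ converges uniformly to $\chi_0(r):=r(1-r)^2(2-r)/12$ as $b\to0$. So we may define the continuous function
\[
\chi:=\chi_0\quad\text{if }d=3,\qquad\chi:=\frac2\pi\int_0^\infty\chi_b\dd b\quad\text{if }d=2.
\]
By \eqref{eq:chi}, $T_1[\chi](k)\le k^{-d-1}$, with equality at $k=2\pi,4\pi,\dots$.

The function $T_1[\chi]$ is the Fourier transform of $\chi(\|x\|)/(4\pi\|x\|)$ on the unit ball of $\R^3$. For $d=3$ let $h$ be this function. For $d=2$ let $h$ be its integral over the third coordinate, which is again non-increasing and has the same radial Fourier transform. In both cases $h_1(t)=\frac12\int_{|t|}^1\chi(r)\dd r$ for $|t|\le1$, and $h_1=0$ elsewhere. Poisson summation gives
\[
h_1(0)=\sum_{n\in\mathbb Z}h_1(n)=\widehat h(0)+2\sum_{n\ge1}(2\pi n)^{-d-1}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFM} E.~Acerbi, N.~Fusco, and M.~Morini. Minimality via second variation for a nonlocal isoperimetric problem. \emph{Comm. Math. Phys.}, 322:515--557, 2013.

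\bibitem{ACO} G.~Alberti, R.~Choksi, and F.~Otto. Uniform energy distribution for an isoperimetric problem with long-range interactions. \emph{J. Amer. Math. Soc.}, 22:569--605, 2009.

\bibitem{AFP} L.~Ambrosio, N.~Fusco, and D.~Pallara. \emph{Functions of bounded variation and free discontinuity problems}. Oxford University Press, 2000.

\bibitem{Be} J.~Beck. Sums of distances between points on a sphere---an application of the theory of irregularities of distribution to discrete geometry. \emph{Mathematika}, 31:33--41, 1984.

\bibitem{BMO} C.~Beltr\'an, J.~Marzo, and J.~Ortega-Cerd\`a. A set of points with optimal $L^2$ spherical cap discrepancy. arXiv:2609.27708, 2026.

\bibitem{BB} D.~Bilyk and J.~S. Brauchart. On the lower bounds for the spherical cap discrepancy. arXiv:2502.15984, 2025.

\bibitem{BDM} D.~Bilyk, F.~Dai, and R.~Matzke. The Stolarsky principle and energy optimization on the sphere. \emph{Constr. Approx.}, 48:31--60, 2018.

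\bibitem{BSSW} J.~S. Brauchart, E.~B. Saff, I.~H. Sloan, and R.~S. Womersley. QMC designs: optimal order quasi Monte Carlo integration schemes on the sphere. \emph{Math. Comp.}, 83:2821--2851, 2014.

\bibitem{CLV} E.~Carneiro, F.~Littmann, and J.~D. Vaaler. Gaussian subordination for the Beurling--Selberg extremal problem. \emph{Trans. Amer. Math. Soc.}, 365:3493--3534, 2013.

\bibitem{CK} H.~Cohn and A.~Kumar. Universally optimal distribution of points on spheres. \emph{J. Amer. Math. Soc.}, 20:99--148, 2007.

\bibitem{CKMRV} H.~Cohn, A.~Kumar, S.~D. Miller, D.~Radchenko, and M.~Viazovska. Universal optimality of the $E_8$ and Leech lattices and interpolation formulas. \emph{Ann. of Math. (2)}, 196:983--1082, 2022.

\bibitem{DR1} S.~Daneri and E.~Runa. Exact periodic stripes for minimizers of a local/nonlocal interaction functional in general dimension. \emph{Arch. Ration. Mech. Anal.}, 231:519--589, 2019.

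\bibitem{DR2} S.~Daneri and E.~Runa. A rigorous approach to pattern formation for isotropic isoperimetric problems with competing nonlocal interactions. Preprint, 2024.

\bibitem{Eh} M.~Ehler. Optimal asymptotic bounds for design curves on manifolds. arXiv:2611.01895, 2026.

\bibitem{EGNS} M.~Ehler, M.~Gr\"af, S.~Neumayer, and G.~Steidl. Curve based approximation of measures on manifolds by discrepancy minimization. \emph{Found. Comput. Math.}, 21:1595--1642, 2021.

\bibitem{EG} M.~Ehler and K.~Gr\"ochenig. $t$-design curves and mobile sampling on the sphere. \emph{Forum Math. Sigma}, 11:e105, 2023.

\bibitem{Ga} B.~Galerne. Computation of the perimeter of measurable sets via their covariogram. Applications to random sets. \emph{Image Anal. Stereol.}, 30:39--51, 2011.

\bibitem{GLL} A.~Giuliani, J.~L. Lebowitz, and E.~H. Lieb. Periodic minimizers in 1D local mean field theory. \emph{Comm. Math. Phys.}, 286:163--177, 2009.

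\bibitem{GS} A.~Giuliani and R.~Seiringer. Periodic striped ground states in Ising models with competing interactions. \emph{Comm. Math. Phys.}, 347:983--1007, 2016.

\bibitem{Gn} T.~Gneiting. Criteria of P\'olya type for radial positive definite functions. \emph{Proc. Amer. Math. Soc.}, 129:2309--2318, 2001.

\bibitem{Le} P.~Leopardi. Diameter bounds for equal area partitions of the unit sphere. \emph{Electron. Trans. Numer. Anal.}, 35:1--16, 2009.

\bibitem{MS} M.~Morini and P.~Sternberg. Cascade of minimizers for a nonlocal isoperimetric problem in thin domains. \emph{SIAM J. Math. Anal.}, 46:2033--2051, 2014.

\bibitem{Mu} S.~M\"uller. Singular perturbations as a selection criterion for periodic minimizing sequences. \emph{Calc. Var. Partial Differential Equations}, 1:169--204, 1993.

\bibitem{OK} T.~Ohta and K.~Kawasaki. Equilibrium morphology of block copolymer melts. \emph{Macromolecules}, 19:2621--2632, 1986.

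\bibitem{OAI} OpenAI. Universal optimality of the triangular lattice. Preprint, \url{github.com/openai/math}, 2026.

\bibitem{ST} P.~Sternberg and I.~Topaloglu. On the global minimizers of a nonlocal isoperimetric problem in two dimensions. \emph{Interfaces Free Bound.}, 13:155--169, 2011.

\bibitem{St} K.~B. Stolarsky. Sums of distances between points on a sphere. II. \emph{Proc. Amer. Math. Soc.}, 41:575--582, 1973.

\bibitem{Sz} G.~Szeg\H{o}. \emph{Orthogonal polynomials}. American Mathematical Society, fourth edition, 1975.

\end{thebibliography}

\end{document}
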